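\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[top=35truemm,bottom=35truemm,left=30truemm,right=30truemm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}[1]{\widetilde{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
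\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Unramified tori and the upper bound conjecture]{Character values on unramified tori and the wavefront upper bound conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a simpler proof of the theorem of Atobe and Ciubotaru on the geometric wavefront sets of $A$-packets of split classical $p$-adic groups with $p$ large.
Their hypothesis on the transfer of nilpotent orbital integrals is not needed, so the local analogue of Jiang's conjecture and the upper bound conjecture follow for these groups without it.
The proof evaluates Arthur's character identities on unramified tori, where they become a product formula for symmetric polynomials, and reads off the wavefront set from degrees by the Springer correspondence.
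\end{abstract}

\maketitle

\section{Introduction}
The second $\SL_2(\C)$ in an $A$-parameter is expected to control the singularities at the identity of the characters in the associated $A$-packet.
For split classical groups with $p$ large, Atobe and Ciubotaru \cite{AC} proved this at the level of dimensions of nilpotent orbits.
They obtained the finer statement about the closure ordering under a hypothesis on the twisted transfer of nilpotent orbital integrals.
This paper gives a simpler proof of their theorem.
No nilpotent orbital integral is transferred in it, and so the hypothesis disappears.
\vskip 10pt

Throughout, $F$ is a non-archimedean local field of characteristic zero, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\Fq$ of characteristic $p$.
The group $H$ is one of the split groups $\SO_{2n+1}$, $\Sp_{2n}$, $\SO_{2n}$, said to be of type $B$, $C$, $D$, respectively.
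We assume that $p>6n$.

\subsection{Wavefront set}
Near the identity, the character of an irreducible representation $\pi$ of $H(F)$ has the Harish-Chandra--Howe expansion \cite{HC}
\[
\Theta_\pi(\exp X)=\sum_{\oo}c_\oo(\pi)\hat\mu_\oo(X),
\]
where $\oo$ runs over the nilpotent $H(F)$-orbits in the Lie algebra $\h(F)$.
We identify a geometric nilpotent orbit with its Jordan type, so that the closure ordering is the dominance ordering of partitions.
Let $\bar\NN(\pi)$ be the set of types of the orbits $\oo$ with $c_\oo(\pi)\neq0$.
The set $\bar\NN(\pi)^{\max}$ of its maximal elements is the \emph{geometric wavefront set} of $\pi$.
The same notation applies to $\GL_m$.

\begin{rem}
For $H=\SO_{2n}$, parameters, representations and nilpotent orbits are taken up to conjugation by the full orthogonal group, as in \cite{Ar} and \cite[Remark 1.5]{AC}.
\end{rem}

\subsection{$A$-parameters and $A$-packets}\label{sec.A}
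Let $\psi\colon W_F\times\SL_2(\C)\times\SL_2(\C)\rightarrow H^\vee$ be an $A$-parameter, and let $\Pi_\psi$ be its $A$-packet.
Through the standard representation $H^\vee\subset\GL_m(\C)$, it also gives an irreducible self-dual representation $\pi_\psi$ of $G(F)=\GL_m(F)$, with trivial central character.
We extend $\pi_\psi$ to a representation $\tl\pi_\psi$ of $G(F)\rtimes\langle\theta\rangle$, where $\theta$ is the outer involution preserving the standard pinning.

Let $\lambda=\lambda(\psi)$ be the partition of $m$ formed by the dimensions of the irreducible summands of the restriction of $\psi$ to the second $\SL_2(\C)$.
Its \emph{dual} $d_{H^\vee}(\lambda)$ is the largest Jordan type in $\h$ that is dominated by $(\lambda^t)^+$, $(\lambda^t)^-$ or $\lambda^t$ in type $B$, $C$ or $D$, respectively.
Here $\lambda^t$ is the transpose, ``$+$'' adds $1$ to the first part, and ``$-$'' subtracts $1$ from the last nonzero part.

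Write $\psi=\psi_1\oplus\psi_2$, where all parts of $\lambda(\psi_1)$ are odd and all parts of $\lambda(\psi_2)$ are even.
Both summands have trivial determinant.
Hence $\psi_i$ is an $A$-parameter for a split classical group $H_i$, and $(H_1,H_2)$ has type $(B,B)$, $(C,D)$ or $(D,D)$ when $H$ has type $B$, $C$ or $D$.
We use the following two assertions of \cite[Theorem 2.2.1]{Ar}.
\begin{description}
\item[(E1)] There is a stable virtual character $S\Theta_\psi$ of $H(F)$ whose twisted transfer is $\Theta_{\tl\pi_\psi}$.
\item[(E2)] The sum $\sum_{\pi\in\Pi_\psi}\Theta_\pi$ is the transfer of $S\Theta_{\psi_1}\otimes S\Theta_{\psi_2}$ from $H_1\times H_2$.
\end{description}
The second is the case $s=s_\psi$ of the endoscopic character identity.
For even orthogonal groups, these characters are averaged under the full orthogonal group.

\subsection{Conjectures and the main result}
The first conjecture is the local analogue \cite[Conjecture 1.7]{LS1} of a conjecture of Jiang \cite{J}.

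\begin{conj}[Jiang's conjecture]\label{jiang}
If $\pi\in\Pi_\psi$ and $\nu\in\bar\NN(\pi)$, then $\nu\leq d_{H^\vee}(\lambda(\psi))$.
Some $\pi\in\Pi_\psi$ has wavefront set $\{d_{H^\vee}(\lambda(\psi))\}$.
\end{conj}

The second is due to Ciubotaru--Kim \cite{CK} and Hazeltine--Liu--Lo--Shahidi \cite{HLLS}.
For an $L$-parameter $\phi$, let $\lambda_\phi$ be the partition given by $\phi|_{\SL_2(\C)}$.
Let $\hat\pi$ denote the Zelevinsky--Aubert dual of $\pi$.

\begin{conj}[The upper bound conjecture]\label{upper}
If $\pi$ lies in the $L$-packet $\Pi_\phi$ and $\nu\in\bar\NN(\hat\pi)$, then $\nu\leq d_{H^\vee}(\lambda_\phi)$.
If $\phi$ is tempered, then $\hat\pi$ has wavefront set $\{d_{H^\vee}(\lambda_\phi)\}$ for some $\pi\in\Pi_\phi$.
\end{conj}

The earlier results closest to ours are the following.
\begin{itemize}
\item Konno \cite{K} and Varma \cite{V} found generic members in tempered packets by comparing local character expansions, following Shahidi \cite{Sh}.
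\item Ciubotaru, Mason-Brown and Okada \cite{CMBO} treated unipotent representations with real infinitesimal character.
\item Liu and Shahidi \cite{LS1,LS2} reduced parts of Conjecture \ref{jiang} to a statement about twisted general linear groups.
\item Atobe and Ciubotaru \cite[Theorem 1.4]{AC} proved part (1) and the dimension inequality in part (2) of the next theorem. They proved the rest assuming \cite[Hypothesis 2.3]{AC}.
\end{itemize}

\begin{thm}\label{main}
Let $H$ be $\SO_{2n+1}$, $\Sp_{2n}$ or $\SO_{2n}$, split over $F$, with $p>6n$.
Let $\psi$ be an $A$-parameter for $H(F)$, and put $\lambda=\lambda(\psi)$.
\begin{enumerate}
\item There is $\pi\in\Pi_\psi$ with $d_{H^\vee}(\lambda)\in\bar\NN(\pi)$.
\item For all $\pi\in\Pi_\psi$ and $\nu\in\bar\NN(\pi)$, we have $\nu\leq d_{H^\vee}(\lambda)$.
In particular, if $\nu\neq d_{H^\vee}(\lambda)$, then the orbit $\nu$ has smaller dimension than the orbit $d_{H^\vee}(\lambda)$.
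\item Conjectures \ref{jiang} and \ref{upper} hold for $H$.
\end{enumerate}
\end{thm}

\subsection{Outline of the proof}
The values of a character near the identity on unramified tori give class functions on hyperoctahedral groups, and hence symmetric polynomials.
By the Springer correspondence, the partial degrees of these polynomials measure the partial sums of the partitions in the wavefront set (Section \ref{sec.poly}).
For an actual representation no information is lost, because multiplicities are non-negative.

By (E1), the stable character $S\Theta_{\psi_i}$ gives a polynomial $f_i(x,y)$ in two sets of variables.
Its degrees are bounded by the wavefront set of the \emph{untwisted} representation $\pi_{\psi_i}$, since an involution has trace zero on the zero space.
The bound is attained, since an involution has nonzero trace on a space of odd dimension (Section \ref{sec.twist}).
By (E2), the polynomials of $\Pi_\psi$ are obtained from the product
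\[
f_1(x'+x'',\,y'+y'')\,f_2(x'+y'',\,y'+x'').
\]
The theorem follows by adding degrees (Section \ref{sec.standard}).

Besides Arthur's identities, the inputs are the explicit formula for transfer factors, the Springer correspondence over $\Fq$, and two results of M{\oe}glin--Waldspurger \cite[I.16, I.17, II.2]{MW}.
With their normalization of measures, these two results read as follows.
\begin{description}
\item[(MW1)] If $\oo$ is maximal among the orbits with $c_\oo(\pi)\neq0$, then $c_\oo(\pi)>0$.
\item[(MW2)] We have $\bar\NN(\pi_\psi)^{\max}=\{\lambda(\psi)^t\}$, and the coefficient of this orbit is $1$.
\end{description}
Compared with \cite{AC}, we do not need the twisted local character expansion, the theorems of Konno and Varma, the unipotent case \cite{CMBO}, or Waldspurger's classification and transfer of stable nilpotent distributions \cite{W1}.
The induction on the rank and the combinatorial comparison of Waldspurger's map with the duality are not needed either.

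Several ideas are borrowed.
The combination of (E2) with (MW1) comes from \cite{LS1} and \cite{AC}.
Testing a local character expansion on cosets of lattices is the method of \cite{MW} and Barbasch--Moy \cite{BM}, and traces of $\theta$ on isotypic subspaces are used in \cite{K,V}.
Unramified tori and the Springer correspondence for reductive quotients are basic tools in \cite{W1}.
Our multiplication of leading monomials corresponds to the addition of bipartitions in \cite[XI.15]{W1}.

\section{Lattices and symmetric polynomials}\label{sec.poly}
In this section, we attach polynomials to a representation and relate their degrees to its wavefront set.

\subsection{Partitions}
A \emph{space} is a finite-dimensional vector space with a non-degenerate form that is alternating (type $C$) or symmetric (type $B$ in odd dimension, type $D$ in even dimension).
Its rank is the integer part of half its dimension.
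For a type $\star$ and an integer $d$, set
\[
c_\star(d)=d^2-\kappa_\star d,\qquad \kappa_B=2,\quad\kappa_C=1,\quad\kappa_D=0.
\]

Partitions are extended by infinitely many zeros, and $\Sigma_k(\nu)$ is the sum of the first $k$ terms of a sequence $\nu$.
We call $k$ a \emph{break} of $\nu$ if $\nu_k>\nu_{k+1}$.
The function $k\mapsto\Sigma_k(\nu)$ is concave and non-decreasing, and changes slope only at breaks.
So for partitions of the same size,
\begin{equation}\label{break}
\nu\leq\rho\iff\Sigma_k(\nu)\leq\Sigma_k(\rho)\text{ for every break $k$ of $\nu$}.
\end{equation}

Call a part \emph{bad} if it is odd in type $C$, or even (possibly zero) in types $B$ and $D$.
In the Jordan type $\nu$ of a nilpotent element of type $\star$, the bad parts come in consecutive pairs $(a,a)$.
Let $\nu^\flat$ be the sequence obtained on replacing each such pair by $(a-1,a+1)$.
Then
\begin{equation}\label{flat}
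\Sigma_k(\nu^\flat)\text{ is the largest integer $\leq\Sigma_k(\nu)$ that is congruent to $c_\star(k)$ modulo $2$},
\end{equation}
and $\Sigma_k(\nu^\flat)=\Sigma_k(\nu)$ at every break $k$.

\subsection{Finite Lie algebras}
Let $W_n$ be the group of signed permutations, with its sign character $\det$.
Let $\eps(w)$ be $-1$ raised to the number of negative cycles of $w$.
Take two infinite sets of variables $x$ and $y$, with power sums $p_a(x)$ and $p_a(y)$.
Let $p_w$ be the product, over the cycles of $w$, of $p_a(x)\pm p_a(y)$, where $a$ is the length and $\pm$ is the sign of the cycle.
For a class function $\Phi$ on $W_n$, put
\[
\ch(\Phi)=\frac1{|W_n|}\sum_{w\in W_n}\det(w)\Phi(w)\,p_w.
\]
For class functions on $W_{n'}\times W_{n''}$ we define $\ch$ in the same way, using $x',y'$ for the first factor and $x'',y''$ for the second.
The result has \emph{bidegree} $(n',n'')$.

We recall some standard properties \cite[Chapter I, Appendix B]{Mac}.
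The irreducible character $\chi_{\alpha;\beta}$ of $W_n$ satisfies $\ch(\det\cdot\chi_{\alpha;\beta})=s_\alpha(x)s_\beta(y)$, a product of Schur functions.
The map $\ch$ turns induction into multiplication, and multiplication by $\eps$ into the exchange of $x$ and $y$.
It turns restriction to the subgroups $W_{n'}\times W_{n''}$ into the substitution $(x,y)\mapsto(x'+x'',y'+y'')$, where $+$ denotes the union of sets of variables.

Let $X$ lie in the Lie algebra of a space of rank $n$.
Its characteristic polynomial is $P_X(T^2)$ or $TP_X(T^2)$, with $P_X$ monic of degree $n$.
Call a monic polynomial $P\in\Fq[T]$ of degree $n$ \emph{regular} if it is separable and $P(0)\neq0$.
It defines a conjugacy class $w(P)$ in $W_n$: an irreducible factor of degree $a$ gives a cycle of length $a$, which is positive exactly when the roots are squares in $\mathbb{F}_{q^a}$.
Every class occurs.
Indeed, if $\zeta$ generates $\mathbb{F}_{q^a}^\times$, then the multiples of $\zeta$ and of $\zeta^2$ by the $(q-1)/2\geq n$ squares in $\Fq^\times$ give at least $n/a$ irreducible polynomials of each sign.

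For a given space over $\Fq$, every regular $P$ is of the form $P_Z$, with one exception.
In type $D$, the condition is that $\eps(w(P))$ be $1$ if the space is split, and $-1$ otherwise.
We call the classes that occur \emph{relevant}.

Now let $l',l''$ be spaces over $\Fq$, of types $\star',\star''$ and ranks $n',n''$.
Let $\bar\h$ be the product of their Lie algebras.
The \emph{type} of a nilpotent element $(Y',Y'')\in\bar\h$ is the union $\nu'\cup\nu''$ of the two Jordan types.
We call $Z=(Z',Z'')\in\bar\h$ \emph{very regular} if $P_Z=P_{Z'}P_{Z''}$ is regular.
It then has a pair of classes $(w',w'')$, and every pair of relevant classes arises.

Fix a character $\chi$ of $F$ that is trivial on $\varpi\OO$ but not on $\OO$.
Let $\varphi$ be a function on $\bar\h$ that is supported on nilpotent elements and invariant under the isometry groups of $l'$ and $l''$.
Put
\[
\hat\varphi(Z)=\sum_{Y\in\bar\h}\varphi(Y)\chi(\tr\,YZ).
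\]
By part (1) of the next proposition, $\hat\varphi$ defines a class function on $W_{n'}\times W_{n''}$, which we take to be zero on irrelevant pairs.
Let $f_\varphi$ be its image under $\ch$.

For a finite set $I$ of variables, let $d'(I)$ be the number of its members in $x'$ minus the number in $y'$, and define $d''(I)$ likewise.
For a monomial $M$, let $\deg_IM$ be its total degree in the variables of $I$, and put
\[
c(I)=c_{\star'}(d'(I))+c_{\star''}(d''(I)),\qquad \wt_I(M)=2\deg_IM-c(I).
\]
The following consequence of the Springer correspondence is proved in Section \ref{sec.proofS}.

\begin{prop}\label{springer}
Let $\varphi$ be as above.
\begin{enumerate}
\item For very regular $Z$, the value $\hat\varphi(Z)$ depends only on $(w',w'')$.
\item If a monomial $M$ occurs in $f_\varphi$, then the support of $\varphi$ contains an element whose type $\nu$ satisfies $\wt_I(M)\leq\Sigma_{|I|}(\nu)$ for all $I$.
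\end{enumerate}
Now let $\nu$ be maximal among the types of the elements in the support of $\varphi$.
\begin{enumerate}
\setcounter{enumi}{2}
\item Suppose that $\varphi\geq0$.
For each break $k$ of $\nu$, there are a monomial $M$ of $f_\varphi$ and a set $I$ of $k$ variables with $\wt_I(M)\geq\Sigma_k(\nu)$.
\item Suppose that $l''=0$, that $l'$ has type $B$ or $C$, that $\varphi$ is invariant under similitudes, and that at most one positive part of $\nu$ has odd multiplicity.
Then there are a monomial $M$ of $f_\varphi$ and an enumeration $z_1,z_2,\dots$ of $x'+y'$ with $\wt_{\{z_1,\dots,z_k\}}(M)\geq\Sigma_k(\nu^\flat)$ for all $k$.
\end{enumerate}
\end{prop}

\subsection{Lattices}\label{sec.lattice}
Let $V$ be a space over $F$.
A lattice $L\subset V$ is \emph{good} if $\varpi L^\vee\subset L\subset L^\vee$ and $L^\vee/L$ has even dimension.
Then $l'=L/\varpi L^\vee$ and $l''=L^\vee/L$ are spaces over $\Fq$, the form on $l''$ being rescaled by $\varpi$.
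Let $\fA\subset\End(V)$ be the order stabilizing $L$ and $L^\vee$, and let $\fJ$ be its radical.
Thus $\fA/\fJ=\End(l')\times\End(l'')$, and $\fJ$ is the annihilator of $\fA$ for the pairing $\chi(\tr\,XY)$.

Let $\h$ be the Lie algebra of the space $V$, and put $\h_0=\h(F)\cap\fA$ and $\h_+=\h(F)\cap\fJ$.
Then $\h_0/\h_+=\bar\h$, and the stabilizer of $L$ in the isometry group of $V$ maps onto the product of the isometry groups of $l'$ and $l''$.

For the group $H$, we take $V$ split with a self-dual lattice.
Then $(\star',\star'')$ is $(B,D)$, $(C,C)$ or $(D,D)$, both $l'$ and $l''$ are split, and all ranks with $n'+n''=n$ occur.

Only finitely many representations and isometry classes of pairs $(V,L)$ enter the proof.
We fix an \emph{even} integer $r$ that is large enough for all of them in the following sense.
The groups $K=\exp(\varpi^r\h_0)$ and $K^+=\exp(\varpi^r\h_+)$ are defined, $\exp$ identifies $K/K^+$ with $\bar\h$, and the local character expansions hold on $K$.

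For $Y\in\bar\h$, let $\pi[Y]$ be the subspace of $\pi$ on which $\exp(\varpi^rX)\in K$ acts by $\chi(\tr\,XY)$.
Put $\varphi_{\pi,L}(Y)=\dim\pi[Y]$.
Integrating the local character expansion against this character of $K$ gives
\begin{equation}\label{mult}
\varphi_{\pi,L}(Y)=\sum_\oo c_\oo(\pi)\,\mu_\oo\bigl(\varpi^{-r}(Y+\h_+)\bigr).
\end{equation}
If $X_0\in\h_0$ lifts $Z\in\bar\h$, then $\hat\varphi_{\pi,L}(Z)$ is the trace of $\exp(\varpi^rX_0)$ on $\pi^{K^+}$.
Therefore
\begin{equation}\label{average}
\hat\varphi_{\pi,L}(Z)\text{ is the average of $\Theta_\pi(\exp\varpi^rX)$ over $X\in X_0+\h_+$}.
\end{equation}
The same definitions and formulas apply to $\GL(V)$, with $\fA$ and $\fJ$ in place of $\h_0$ and $\h_+$.

\begin{lem}\label{support}
Let $\pi$ be an irreducible representation of $H(F)$ or of $\GL(V)$.
\begin{enumerate}
\item If $\pi[Y]\neq0$, then $Y$ is nilpotent and its type is dominated by a member of $\bar\NN(\pi)$.
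\item In the case of $H(F)$, for each $\nu\in\bar\NN(\pi)^{\max}$ there are a good lattice $L$ and $Y\in\bar\h$ of type $\nu$ with $\pi[Y]\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Nilpotent orbits are stable under multiplication by the square $\varpi^r$.
So the measure in \eqref{mult} is positive if $\oo$ meets $Y+\h_+$, and zero otherwise.
If $N\in Y+\h_+$ is nilpotent, then so is $Y$.
Since $L/\varpi L$ is an extension of $l'$ by $l''$, the rank of $N^j$ is at least that of $Y^j$ for every $j$.
Hence the type of $N$ dominates that of $Y$, which gives (1).

For (2), take $N$ of type $\nu$ in an orbit with nonzero coefficient.
By the classification of nilpotent orbits (see \cite[I.6]{W1}), $V$ is an orthogonal sum of single Jordan blocks of $N$ and of dual pairs of Jordan blocks.
On each summand there is a Jordan basis whose Gram matrix is a scalar multiple of a signed permutation matrix.
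After rescaling the basis, the scalar has valuation $0$ or $1$.
These bases span a good lattice for which the reduction $Y$ of $N$ has type $\nu$.
By maximality, only orbits of type $\nu$ contribute to \eqref{mult}, and the sum is positive by (MW1).
\end{proof}

\begin{lem}\label{hensel}
Suppose that $X_0\in\h_0$ has very regular reduction $Z$.
Then $X\mapsto P_X$ carries the uniform probability measure on $X_0+\h_+$ to that on the set of monic lifts of $P_Z$ to $\OO[T]$.
\end{lem}
\begin{proof}
As $p>n$, the traces $\tr\,X^{2i}$ for $1\leq i\leq n$ are $\OO$-polynomial coordinates on the set of polynomials $P_X$.
Their derivatives in the directions $X^{2j-1}\in\h_0$ form the matrix $(2i\,\tr\,X^{2i+2j-2})_{1\leq i,j\leq n}$.
Its determinant is a unit times $P_X(0)\,\mathrm{disc}(P_X)$, and so is a unit.
Now apply Hensel's lemma on each coset of $\varpi\h_0$ in $X_0+\h_+$.
\end{proof}

\subsection{Transfer factors}
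As identities of functions, (E1) and (E2) have the form
\begin{equation}\label{identity}
D(\delta)^{1/2}\Theta(\delta)=\mathrm{const}\cdot\sum_\gamma\Delta(\gamma,\delta)D(\gamma)^{1/2}S\Theta(\gamma);
\end{equation}
see \cite[Section 1]{W3}.
Here $\delta$ is strongly regular, $\gamma$ runs over the stable classes matching $\delta$, the functions $D$ are the Weyl discriminants, and $\Delta$ omits the factor $\Delta_{IV}$.
We use \eqref{identity} at the following elements.

For (E2), we take $\delta=\exp(\varpi^rX)$, where $X\in\h_0$ has very regular reduction.
The matching elements are the pairs $(\exp\varpi^rX_1,\exp\varpi^rX_2)$ with $P_{X_1}P_{X_2}=P_X$.
Such a factorization distributes the cycles of $w'$ and $w''$ between two classes $w_1$ and $w_2$.
Let $w_2''$ consist of the cycles of $w''$ that go to $w_2$.

For (E1), identify $G(F)\rtimes\theta$ with the set of non-degenerate bilinear forms on $F^m$.
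Let $\eta$ be a form that is alternating if $m$ is even and symmetric if $m$ is odd.
It is an involution in $G(F)\rtimes\theta$, conjugate to $\theta$ over $\overline F$, and its centralizer in $G$ is its isometry group.
A good lattice in the space $(F^m,\eta)$ gives lattices $\g^\eta_0\supset\g^\eta_+$ as above, with quotient $\bar\g^\eta$.
We take $\delta=\exp(\varpi^rX/2)\eta$, where $X\in\g^\eta_0$ has very regular reduction.
The matching elements of $H(F)$ are the $\exp(\varpi^rX_H)$ with $P_{X_H}=P_X$.

\begin{lem}\label{factor}
At these elements, all discriminants in \eqref{identity} are independent of $X$.
Up to a nonzero constant, $\Delta$ equals
\begin{enumerate}
\item $\eps(w'')$ for {\rm(E1)} in type $D$, and $1$ for {\rm(E1)} in types $B$ and $C$;
\item $\eps(w_2'')$ for {\rm(E2)}.
\end{enumerate}
\end{lem}
\begin{proof}
Every root takes a unit value on $X$.
In the twisted case, $1-\mathrm{Ad}(\delta)$ has unit determinant on the $(-1)$-eigenspace of $\eta$.
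This proves the first claim.

We recall the shape of Waldspurger's formula \cite[Proposition 1.10]{W2}.
Up to a line, the underlying space is an orthogonal sum of algebras $E_j$, each quadratic and \'etale over a finite extension $E_j^0$ of $F$.
The form (in the twisted case, $\delta$ itself) is $\tr_{E_j/F}(a_j\bar vv')$ on $E_j$.
Let $u_j\in E_j$ be the corresponding eigenvalue of $\gamma$, and let $R$ be the monic polynomial whose roots are the conjugates of all the $u_j$.
Then, up to a constant,
\[
\Delta=\prod_{j\in J,\ E_j\text{ a field}}\mathrm{sgn}_{E_j/E_j^0}(C_j).
\]
Here $C_j$ is $a_j^{\pm1}$ times a product of integer powers of $-1$, $2$, $u_j$, $u_j\pm1$, $R'(u_j)$, $R(-1)$ and a constant determined by the pinning.
That constant is a unit, as we may take the pinning over $\OO$.
For (E2), the set $J$ consists of the indices belonging to $H_2$.
For (E1), it consists of all indices in type $D$, and is empty otherwise.

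In our situation the $E_j$ are unramified, and the fields among them correspond to the negative cycles.
The elements $u_j-1$ and the differences of roots of $R$ have the even valuation $r$, while $u_j$, $u_j+1$ and $R(-1)$ are units.
So the $j$-th sign is $(-1)^{\mathrm{val}(a_j)}$.
Since $\OO[X]$ is \'etale over $\OO$, the lattice $L$ decomposes along the $E_j$.
Hence $\mathrm{val}(a_j)$ is even if the cycle belongs to $w'$, and odd if it belongs to $w''$.

When $H$ in (E1) or $H_1$ in (E2) is the split group $\SO_2$, the transfer is a parabolic induction.
In that case $\Delta$ and the asserted sign are both $1$.
\end{proof}

\section{Twisted endoscopy}\label{sec.twist}
In this section, we assume that all parts of $\lambda=\lambda(\psi)$ have the same parity, and we put $\rho=\lambda^t$.
The parts of $\rho$, with the possible exception of the first, then come in equal pairs.
So $\rho$ is a Jordan type for the spaces $(F^m,\eta)$, which have type $C$ for even $m$ and type $B$ for odd $m$.
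We form $\rho^\flat$ with respect to this type.

\subsection{The polynomial of a stable character}
Fix $\eta$ and a good lattice $L$ in $(F^m,\eta)$.
The involution $\eta$ normalizes the subgroups $K=\exp(\varpi^r\fA)$ and $K^+=\exp(\varpi^r\fJ)$ of $G(F)$.
It permutes the spaces $\pi_\psi[Y]$ for $Y\in\fA/\fJ$, and the indices $Y$ that it fixes form $\bar\g^\eta$.
Define an invariant function on $\bar\g^\eta$ by
\[
\varphi_{\eta,L}(Y)=\tr\bigl(\tl\pi_\psi(\eta)\mid\pi_\psi[Y]\bigr).
\]

\begin{lem}\label{twistedsupport}
The function $\varphi_{\eta,L}$ is supported on nilpotent elements of type $\leq\rho$.
If $L$ is self-dual, then it is invariant under similitudes and is nonzero at every element of type $\rho$.
\end{lem}
\begin{proof}
The first claim follows from Lemma \ref{support}\,(1) and (MW2).
Let $L$ be self-dual.
A similitude in $\GL(L)$ commutes with $\eta$ up to a scalar, and $\pi_\psi$ has trivial central character.
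This gives the invariance.

For $Y$ of type $\rho$, it now suffices to show that $\dim\pi_\psi[Y]$ is odd.
Only the orbit $\rho$ contributes to \eqref{mult}, so by (MW2) this dimension depends only on $\lambda$.
We may therefore take $\psi$ trivial on $W_F\times\SL_2(\C)$.
Then $\pi_\psi^{K^+}$ is the space of functions on $\FF(\OO/\varpi^{r+1})$, where $\FF$ is the variety of flags $(U_j)$ with $\dim U_j/U_{j-1}=\lambda_j$.

The orbits of $K$ on this set are the fibers over $\FF(\OO/\varpi^r)$.
The functions on a fiber contain the character $Y$ once if the underlying flag over $\Fq$ satisfies $YU_j\subset U_{j-1}$ for all $j$, and not at all otherwise.
The only such flag is $U_j=\ker Y^j$.
Hence $\dim\pi_\psi[Y]=q^{(r-1)\dim\FF}$, which is odd.
\end{proof}

Let $\tl P\in\OO[T]$ be monic of degree $n$ with regular reduction.
Put $S_\psi(\tl P)=S\Theta_\psi(\exp\varpi^rX_H)$ if $\tl P=P_{X_H}$ for some $X_H\in\h(F)$.
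This is well defined by stability.
Such an $X_H$ exists unless $H$ has type $D$ and the class $w$ of the reduction has $\eps(w)=-1$; in that case put $S_\psi(\tl P)=0$.

\begin{prop}\label{stable}
For regular $P\in\Fq[T]$, the average of $S_\psi(\tl P)$ over the monic lifts $\tl P$ of $P$ depends only on $w=w(P)$.
Denote it by $\Phi_\psi(w)$.
Then, for very regular $Z\in\bar\g^\eta$ and up to a nonzero constant,
\[
\hat\varphi_{\eta,L}(Z)=
\begin{cases}
\Phi_\psi(w'\times w'')&\text{if $H$ has type $B$ or $C$},\\
\Phi_\psi(w'\times w'')\,\eps(w'')&\text{if $H$ has type $D$}.
\end{cases}
\]
\end{prop}
\begin{proof}
Let $X_0\in\g_0^\eta$ lift $Z$, and put $h_0=\exp(\varpi^rX_0/2)$.
Then $\hat\varphi_{\eta,L}(Z/2)$ is the trace of $h_0\eta$ on $\pi_\psi^{K^+}$.
This is the average over $h_0K^+\eta$ of the twisted character, which is a locally integrable function by \cite{Cl}.

Consider the pro-$p$ group $\Gamma=K^\eta K^+$.
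The map
\[
\Gamma\times\Gamma^\eta\rightarrow\Gamma\eta,\qquad(g,h)\mapsto g\,h\eta\,g^{-1}
\]
preserves the uniform probability measures.
Indeed, in each finite quotient, an element of $\Gamma\eta$ is uniquely a commuting product of an element of $\Gamma$ and an involution, and these involutions are $\Gamma$-conjugate by Sylow's theorem.
As $K/K^+$ is abelian, the preimage of $h_0K^+\eta$ is $\Gamma\times h_0(K^+)^\eta$.
Hence $\hat\varphi_{\eta,L}(Z/2)$ is the average of $\Theta_{\tl\pi_\psi}(\exp(\varpi^rX/2)\eta)$ over $X\in X_0+\g^\eta_+$.

By \eqref{identity} and Lemmas \ref{factor} and \ref{hensel}, this is a nonzero constant times the average of $S_\psi$ over the lifts of $P_Z$, multiplied by $\eps(w'')$ in type $D$.
When $L$ is self-dual, every regular $P$ is some $P_Z$ and $w''$ is empty.
Since $Z$ and $Z/2$ have the same classes, both claims follow from Proposition \ref{springer}\,(1).
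\end{proof}

We put $f_\psi=\ch(\Phi_\psi)$, with $f_\psi=1$ if $n=0$.

\subsection{The degrees of $f_\psi$}
For a sequence of signs $\sigma=(\sigma_k)_{k\geq1}$, let $f_\psi^\sigma(t_1,t_2,\dots)$ be obtained from $f_\psi$ by taking $x=\{t_k\mid\sigma_k=1\}$ and $y=\{t_k\mid\sigma_k=-1\}$.
For an integer $d$, let $o(d)\in\{0,1\}$ be its parity, and set
\[
g_H(d)=\frac{d^2-2d+o(d)}2,\qquad\frac{d^2-2d-o(d)}2,\qquad\frac{d^2-o(d)}2
\]
if $H$ has type $B$, $C$, $D$, respectively.

\begin{thm}\label{twist}
For every $\sigma$, every monomial $t_1^{e_1}t_2^{e_2}\cdots$ of $f_\psi^\sigma$ satisfies
\begin{equation}\label{bound}
2\Sigma_k(e)\leq\Sigma_k(\rho^\flat)+g_H(\Sigma_k(\sigma))\qquad\text{for all $k\geq1$}.
\end{equation}
Moreover, for some $\sigma$ there is a monomial for which equality holds for all $k$.
\end{thm}

We call such a $\sigma$ \emph{extremal} for $\psi$.

\begin{proof}
Let $f^\circ$ be $f_\psi(x'+x'',y'+y'')$ in types $B$ and $C$, and $f_\psi(x'+y'',y'+x'')$ in type $D$.
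Apply Proposition \ref{stable}.
For even $m$, the part of $f^\circ$ of any bidegree is a multiple of some $f_{\varphi_{\eta,L}}$.
For odd $m$, it is a linear combination of at most two of them, one with $l''$ split and one with $l''$ non-split.
So Lemma \ref{twistedsupport} and Proposition \ref{springer}\,(2) give
\begin{equation}\label{twistwt}
\wt_I(M)\leq\Sigma_{|I|}(\rho)
\end{equation}
for all monomials $M$ of $f^\circ$ and all $I$.
The weight is taken with $(\star',\star'')=(C,C)$ for even $m$, and $(B,D)$ for odd $m$.

Fix $\sigma$, a monomial of $f_\psi^\sigma$, and $k$.
Put $I=\{t_1,\dots,t_k\}$, $d=\Sigma_k(\sigma)$, $a=\lceil d/2\rceil$ and $b=\lfloor d/2\rfloor$.
We regard the monomial as a monomial of $f^\circ$ by declaring $|b|$ of the variables in $I$ having the sign of $d$ to be doubly primed, and all other variables to be primed.
Then $(d'(I),d''(I))$ is $(a,b)$ in types $B$ and $C$, and $(a,-b)$ in type $D$.
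So $c(I)$ equals
\[
c_C(a)+c_C(b),\qquad c_B(a)+c_D(b),\qquad c_C(a)+c_C(-b)
\]
in types $B$, $C$, $D$, respectively.
Since $a+b=d$, $a-b=o(d)$ and $a^2+b^2=(d^2+o(d))/2$, this is $g_H(d)$ in each case.
Thus \eqref{twistwt} reads $2\Sigma_k(e)-g_H(d)\leq\Sigma_k(\rho)$.
The left side is even for even $m$, and has the parity of $k$ for odd $m$.
Hence \eqref{flat} gives \eqref{bound}.

Now take $L$ self-dual, so that $f_{\varphi_{\eta,L}}$ is a nonzero multiple of $f_\psi(x',y')$.
By Lemma \ref{twistedsupport}, Proposition \ref{springer}\,(4) applies with $\nu=\rho$.
It gives $\sigma$ and a monomial of $f_\psi^\sigma$ with
\[
2\Sigma_k(e)\geq\Sigma_k(\rho^\flat)+c_{\star'}(\Sigma_k(\sigma))\qquad\text{for all $k$}.
\]
The difference $c_{\star'}(d)-g_H(d)$ is $(d^2-o(d))/2$ if $H$ has type $B$, and $(d^2-2d+o(d))/2$ otherwise.
Both are non-negative, so equality holds in \eqref{bound}.
\end{proof}

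\section{Standard endoscopy}\label{sec.standard}
We return to an arbitrary $\psi=\psi_1\oplus\psi_2$ as in Section \ref{sec.A}.
Section \ref{sec.twist} applies to each pair $(H_i,\psi_i)$.
We write $f_i=f_{\psi_i}$, $g_i=g_{H_i}$ and $\rho_i=\lambda(\psi_i)^t$, so that $\Sigma_k(\lambda^t)=\Sigma_k(\rho_1)+\Sigma_k(\rho_2)$.

\subsection{The product formula}
For a good lattice $L\subset V$, let $\varphi_L$ be the sum of the $\varphi_{\pi,L}$ over $\pi\in\Pi_\psi$.
In type $D$ we include both conjugates of each $\pi$, so that $\varphi_L$ is invariant under the full isometry groups.
Set
\[
f=f_1(x'+x'',y'+y'')\,f_2(x'+y'',y'+x''),
\]
and let $f^*$ be obtained from $f$ by exchanging $x''$ and $y''$.

\begin{prop}\label{product}
Up to a nonzero constant, $f_{\varphi_L}$ is the part of bidegree $(n',n'')$ of $f$ in type $C$, and of $f+f^*$ in types $B$ and $D$.
\end{prop}
\begin{proof}
Let $X_0\in\h_0$ lift a very regular $Z$, and apply \eqref{identity} for $X\in X_0+\h_+$.
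Each factorization $P_X=P_{X_1}P_{X_2}$ is given by the same number (one or two) of stable classes.
By Hensel's lemma, the factorizations of $P_X$ correspond to those of $P_Z$, and uniformly distributed lifts of $P_Z$ correspond to independent uniformly distributed lifts of the two factors.
So \eqref{average}, Lemmas \ref{hensel} and \ref{factor}, and Proposition \ref{stable} give
\[
\hat\varphi_L(Z)=\mathrm{const}\cdot\sum\Phi_{\psi_1}(w_1)\Phi_{\psi_2}(w_2)\,\eps(w_2'').
\]
The sum is over all distributions of the cycles of $w'$ and $w''$ into classes $w_1,w_2$ of the Weyl groups of the ranks of $H_1,H_2$.

Regard the sum as a function on all of $W_{n'}\times W_{n''}$.
By the rules for restriction, twisting by $\eps$ and induction, its image under $\ch$ is the part of $f$ of bidegree $(n',n'')$.
In type $C$, all pairs are relevant.
In types $B$ and $D$, discarding the pairs with $\eps(w'')=-1$ replaces $f$ by $(f+f^*)/2$.
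In type $D$ the other condition $\eps(w')=1$ is then automatic, since $\Phi_{\psi_i}$ vanishes where $\eps=-1$.
\end{proof}

Put
\[
b_k=\Sigma_k(\rho_1^\flat)+\Sigma_k(\rho_2^\flat)\pm o(k).
\]
Here and in \eqref{parallelogram} below, the sign is $+$ if $H$ has type $B$, and $-$ otherwise.

\begin{lem}\label{dual}
A Jordan type $\nu$ in $\h$ satisfies $\nu\leq d_{H^\vee}(\lambda)$ if and only if $\Sigma_k(\nu)\leq b_k$ at every break $k$ of $\nu$.
\end{lem}
\begin{proof}
Let $\star$ be the type of $H$.
Put $\Sigma_k^*=\Sigma_k(\lambda^t)+1$ in type $B$, and $\Sigma_k^*=\Sigma_k(\lambda^t)$ otherwise.
By the definition of $d_{H^\vee}$ and \eqref{break}, we have $\nu\leq d_{H^\vee}(\lambda)$ if and only if $\Sigma_k(\nu)\leq\Sigma_k^*$ at all breaks of $\nu$.
By \eqref{flat}, both $b_k$ and the value of $\Sigma_k(\nu)$ at a break are congruent to $c_\star(k)$ modulo $2$.
So it suffices to check that $b_k\in\{\Sigma_k^*-1,\Sigma_k^*\}$.

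In type $B$, the parts of $\lambda(\psi_1)$ have even multiplicities.
So all parts of $\rho_1$ are even and $\rho_1^\flat=\rho_1$.
For even $k$ we also have $\Sigma_k(\rho_2^\flat)=\Sigma_k(\rho_2)$, and the claim follows.

In types $C$ and $D$, the same reasoning gives $\rho_2^\flat=\rho_2$.
For odd $k$ we have $\Sigma_k(\rho_1)\equiv\dim\psi_1$ modulo $2$, so $\Sigma_k(\rho_1^\flat)=\Sigma_k(\rho_1)$.
The claim follows again.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Given sequences of signs $\sigma$ and $\tau$, we place the variable $t_k$ in $x'$, $y'$, $x''$ or $y''$ according as $(\sigma_k,\tau_k)$ is $(1,1)$, $(-1,-1)$, $(1,-1)$ or $(-1,1)$.
Then $f$ becomes $f_1^\sigma f_2^\tau$, and $f^*$ becomes $f_1^\tau f_2^\sigma$.
For $I_k=\{t_1,\dots,t_k\}$, we have $\Sigma_k(\sigma)=d'+d''$ and $\Sigma_k(\tau)=d'-d''$, where $d'=d'(I_k)$ and $d''=d''(I_k)$.
The identity $(d'+d'')^2+(d'-d'')^2=2(d'^2+d''^2)$ shows in each of the three types that
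\begin{equation}\label{parallelogram}
g_1(\Sigma_k(\sigma))+g_2(\Sigma_k(\tau))=c(I_k)\pm o(k).
\end{equation}

Let $M_1$ and $M_2$ be monomials of $f_1^\sigma$ and $f_2^\tau$.
Adding the inequalities \eqref{bound} for $\psi_1$ and $\psi_2$, we get
\begin{equation}\label{sum}
\wt_{I_k}(M_1M_2)\leq b_k,
\end{equation}
with equality if and only if \eqref{bound} is an equality for both $M_1$ and $M_2$.
In types $B$ and $D$ we have $g_1=g_2$, so the same holds for monomials of $f_1^\tau$ and $f_2^\sigma$.
Any finite set of variables is an $I_k$ for a suitable labelling.
Hence, by Proposition \ref{product}, every monomial $M$ of every $f_{\varphi_L}$ satisfies $\wt_I(M)\leq b_{|I|}$ for all $I$.

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (2).
We may assume that $\nu$ is maximal in $\bigcup_{\pi\in\Pi_\psi}\bar\NN(\pi)$.
By Lemma \ref{support}, there is a good lattice $L$ such that $\nu$ is a maximal type in the support of the non-negative function $\varphi_L$.
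Proposition \ref{springer}\,(3) then gives $\Sigma_k(\nu)\leq b_k$ at every break $k$ of $\nu$.
So $\nu\leq d_{H^\vee}(\lambda)$ by Lemma \ref{dual}.
The statement on dimensions follows, since the boundary of an orbit has smaller dimension than the orbit.

Next we prove (1).
By Theorem \ref{twist}, we can choose $\sigma$ extremal for $\psi_1$ and $\tau$ extremal for $\psi_2$.
If $\tau$ is also extremal for $\psi_1$, we take $\sigma=\tau$.
Let $M$ be the product of the two monomials that give equality in \eqref{bound}, so that $\wt_{I_k}(M)=b_k$ for all $k$.
By the equality case of \eqref{sum}, this is the only way to write $M$ as a product of monomials of $f_1^\sigma$ and $f_2^\tau$.
So $M$ occurs in $f$.

In types $B$ and $D$, suppose that $M$ also occurs in $f_1^\tau f_2^\sigma$.
By the same equality case, $\tau$ is extremal for $\psi_1$.
Then $\sigma=\tau$, and $M$ has the same coefficient in $f^*$ as in $f$.
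Thus $M$ occurs in $f+f^*$ in any case.

By Proposition \ref{product}, the monomial $M$ occurs in some $f_{\varphi_L}$.
Proposition \ref{springer}\,(2) and Lemma \ref{support}\,(1) give $\pi\in\Pi_\psi$ and $\nu\in\bar\NN(\pi)$ with $\Sigma_k(\nu)\geq b_k$ for all $k$.
At every break $k$ of $d_{H^\vee}(\lambda)$, Lemma \ref{dual} gives $\Sigma_k(d_{H^\vee}(\lambda))\leq b_k$.
Hence $d_{H^\vee}(\lambda)\leq\nu$ by \eqref{break}, and equality holds by (2).

Finally, (1) and (2) together are Conjecture \ref{jiang}.
Conjecture \ref{upper} follows from it in the usual way.
For tempered $\phi$, the duals of the members of $\Pi_\phi$ form the $A$-packet of the parameter $(w,g_1,g_2)\mapsto\phi(w,g_2)$ by \cite[Lemma 4.4.4\,(1)]{AGIKMS}.
The general case reduces to the tempered case for Levi subgroups by \cite[Proposition 2.2]{CK} or \cite[Theorem 1.2]{HLLS}, and the general linear factors are covered by (MW2).
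\end{proof}

\subsection{Preliminaries for proving Proposition \ref{springer}}
Let $l$ be a space over $\Fq$ of type $\star$ and rank $n$.
Consider the pairs $(\oo,\LL)$ defined over $\Fq$, where $\oo$ is a nilpotent orbit of the connected isometry group and $\LL$ is an irreducible equivariant local system on $\oo$.
Let $Q_{\oo,\LL}$ be the characteristic function of the intersection cohomology complex of $(\oo,\LL)$.
In type $D$, we add the two functions attached to a very even partition and treat the sum as one function.

We normalize the Springer correspondence so that the trivial character $\chi_{(n);\emptyset}$ corresponds to the regular orbit.
Its image contains all trivial local systems, and consists of local systems that are equivariant under similitudes.
In type $D$, we attach the same pair to $(\alpha;\beta)$ and $(\beta;\alpha)$.
We need three standard facts.

\begin{description}
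\item[(S1)] The $Q_{\oo,\LL}$ form a basis of the invariant functions on the nilpotent elements, and $Q_{\oo,\LL}$ is supported on $\overline\oo$.
The rational orbits in $\oo(\Fq)$ form a torsor under an elementary abelian $2$-group.
Up to nonzero scalars, the restrictions of the $Q_{\oo,\LL}$ to $\oo(\Fq)$ are the characters of this group.

\item[(S2)] Let $Z$ be very regular of class $w$.
If $(\oo,\LL)$ corresponds to $(\alpha;\beta)$, then $\hat Q_{\oo,\LL}(Z)$ is a nonzero constant times $\det(w)\chi_{\alpha;\beta}(w)$.
If $(\oo,\LL)$ is not in the image of the Springer correspondence, then $\hat Q_{\oo,\LL}(Z)=0$.

\item[(S3)] The bipartition $(\alpha;\beta)$ corresponds to a local system on an orbit of type $\nu$ if and only if merging the two rows
\[
(2\alpha_i-4i+3+\kappa_\star)_{i\geq1},\qquad(2\beta_j-4j+3-\kappa_\star)_{j\geq1}
\]
in decreasing order gives the sequence $(\nu^\flat_k-2k+2)_{k\geq1}$.
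\end{description}

For (S1) and (S2), see \cite{Sp}, \cite[Section 11]{Br}, \cite{Lu2} and \cite{Le}.
The first half of (S2) is the construction of the Springer correspondence by Fourier transform.
In the second half, the complex is a summand of one induced from a cuspidal pair on a Levi subalgebra that is not a Cartan subalgebra.
Its Fourier transform is then supported on elements whose semisimple part is not regular.

Fact (S3) is the description of the Springer correspondence by symbols (\cite[Sections 11--13]{Lu1}, \cite[Section 13.3]{Car}), with the entries doubled and shifted.
For the trivial local system, the passage from $\nu$ to $\nu^\flat$ is a form of the recipe in \cite{AHS}.

Let $i+j=k$.
The first $i$ entries of the first row and the first $j$ entries of the second row add up to
$2\Sigma_i(\alpha)+2\Sigma_j(\beta)-c_\star(i-j)-k(k-1)$.
So (S3) implies
\begin{equation}\label{max}
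\max_{i+j=k}\bigl(2\Sigma_i(\alpha)+2\Sigma_j(\beta)-c_\star(i-j)\bigr)=\Sigma_k(\nu^\flat).
\end{equation}
The maxima for $k=1,2,\dots$ are attained by taking the entries of the two rows in decreasing order.

\subsection{Proof of Proposition \ref{springer}}\label{sec.proofS}
Expand $\varphi$ in the basis $Q_{\oo',\LL'}\otimes Q_{\oo'',\LL''}$.
Then (S2) gives (1).
It also shows that a product
\begin{equation}\label{schur}
s_{\alpha'}(x')s_{\beta'}(y')s_{\alpha''}(x'')s_{\beta''}(y'')
\end{equation}
occurs in the Schur expansion of $f_\varphi$ if and only if the corresponding basis element occurs in $\varphi$.
For a factor of type $D$, the extension by zero replaces $s_\alpha(x)s_\beta(y)$ by $(s_\alpha(x)s_\beta(y)\pm s_\beta(x)s_\alpha(y))/2$, and both terms belong to the same pair $(\oo,\LL)$.

Let $M$ be a monomial of $f_\varphi$.
It is a monomial of some product \eqref{schur} that occurs, attached to orbits of types $\nu'$ and $\nu''$.
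A monomial of $s_\alpha$ has degree at most $\Sigma_i(\alpha)$ in any $i$ variables.
So if $I$ has $k'$ primed and $k''$ doubly primed members, then \eqref{max} gives
\[
\wt_I(M)\leq\Sigma_{k'}(\nu')+\Sigma_{k''}(\nu'')\leq\Sigma_{|I|}(\nu'\cup\nu'').
\]
By the triangularity in (S1), the support of $\varphi$ contains an element of type $\geq\nu'\cup\nu''$.
This proves (2).

Conversely, suppose that a product \eqref{schur} attached to $(\nu',\nu'')$ occurs in $f_\varphi$.
Among the products that occur and dominate it in all four partitions, choose a maximal one.
Its leading monomial $M$ occurs in $f_\varphi$.
The degree of $M$ in the first $i$ variables of $x'$ is at least $\Sigma_i(\alpha')$, and similarly for the other three sets of variables.
By \eqref{max}, for all $k',k''$ there is a set $I$ of $k'+k''$ variables with
\[
\wt_I(M)\geq\Sigma_{k'}(\nu'^\flat)+\Sigma_{k''}(\nu''^\flat).
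\]
For $k''=0$, these sets are the initial segments of one enumeration of $x'+y'$.
A break $k$ of $\nu'\cup\nu''$ is a sum $k'+k''$, where $k'$ and $k''$ are zero or breaks of $\nu'$ and $\nu''$, and for which the right side is $\Sigma_k(\nu'\cup\nu'')$.
So for (3) and (4), it remains to find a product \eqref{schur} in $f_\varphi$ with $\nu'\cup\nu''=\nu$.

Take an element of type $\nu$ in the support of $\varphi$, and let $\oo'\times\oo''$ be its geometric orbit.
By (S1) and the maximality of $\nu$, only the basis elements attached to $\oo'\times\oo''$ contribute to the values of $\varphi$ on this orbit.
In case (3), the coefficient of the trivial local system is a nonzero multiple of the mean of $\varphi$ over the rational orbits in $\oo'\times\oo''$.
This mean is positive, which proves (3).

In case (4), let $u$ be the number of distinct positive parts of $\nu$ that are not bad and have even multiplicity.
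The rational orbits of type $\nu$ are classified by one discriminant for each distinct positive part that is not bad.
If there is a part of odd multiplicity, its discriminant is determined by the others in type $B$, and can be normalized by a similitude in type $C$.
So the similitude-invariant functions on $\oo'(\Fq)$ form a space of dimension $2^u$.

Each of the $u$ parts contributes to the sequence in (S3) a string of even length, with consecutive differences $2$, at distance at least $4$ from all other entries.
Entries in one row differ by at least $4$, so the string alternates between the two rows.
Moving each entry of the string to the other row gives another bipartition attached to $\nu$.
We obtain $2^u$ bipartitions in this way.
Their functions $Q_{\oo',\LL'}$ are linearly independent on $\oo'(\Fq)$, so they span the similitude-invariant functions there.
Hence one of them occurs in $\varphi$, which proves (4). \qed

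\end{document}
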